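\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}{Fact}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newenvironment{Proof}[1][Proof]{\par\noindent{\em #1}. }{\hfill$\Box$\par\medskip}
\newcommand{\R}{{\mathbf R}}\newcommand{\C}{{\mathbf C}}\newcommand{\Z}{{\mathbf Z}}
\newcommand{\K}{{\mathcal K}}\newcommand{\HH}{{\mathcal H}}
\newcommand{\s}{{\mathfrak s}}\newcommand{\ind}{{\rm ind}\,}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{The mass of ALE $4$-manifolds, $L^2$-harmonic forms\\ and the orbifold Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a sharp lower bound for the mass of asymptotically locally Euclidean (ALE) $4$-manifolds of nonnegative scalar curvature, using $L^2$-Hodge theory and spin$^c$ Dirac operators. On any resolution of $\C^2/\Gamma$, the Hein--LeBrun formula for the mass of a K\"ahler metric becomes an inequality valid for all Riemannian metrics, and equality forces the metric to be scalar-flat K\"ahler. We deduce the Hawking--Pope positive action conjecture for all blow-ups of ADE spaces, and for all definite manifolds with group $\Z_2$ at infinity. This solves the Yamabe problem on the corresponding compact orbifolds. We also show that every group of order at least three occurs at infinity of a scalar-flat ALE manifold of negative mass.
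\end{abstract}

\section{Introduction}\label{int}
The positive mass theorem is false for ALE manifolds, and our aim is to find what replaces it in dimension four. We obtain a sharp answer on a class of manifolds containing all resolutions of quotient surface singularities. We then apply it to the orbifold Yamabe problem.

\head{1.1. The positive action problem.}
Let $\Gamma<SO(4)$ be a finite group acting freely on $S^3$. A complete, connected, oriented $4$-manifold $(X,g)$ is \emph{ALE with group $\Gamma$} if the complement of a compact set is identified, preserving orientation, with $\{x\in\R^4: r=|x|>r_0\}/\Gamma$, and
$$
\partial^k(g_{ij}-\delta_{ij})=O(r^{-\tau-k})\quad(k=0,1,2),\qquad \tau>1,\qquad R_g\in L^1 .
$$
Here $R_g$ is the scalar curvature. With $S_r=\{|x|=r\}/\Gamma$, the \emph{mass} is
$$
m(g)=\frac1{12\pi^2}\lim_{r\to\infty}\int_{S_r}(\partial_ig_{ij}-\partial_jg_{ii})\,\nu^j .
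$$
For trivial $\Gamma$, the condition $R_g\ge0$ implies $m(g)\geq 0$ \cite{SY,W}. Hawking and Pope \cite{HP} conjectured that scalar-flat ALE metrics have nonnegative mass for every $\Gamma$, with zero mass only in the half-flat case. LeBrun \cite{Le} found counterexamples. Nakajima \cite{N} and Dahl \cite{Da} proved positivity for spin manifolds whose ends carry constant spinors.

For K\"ahler metrics, Hein and LeBrun \cite{HL} computed the mass exactly:
\begin{equation}\label{HL}
m(g)=-\frac1{3\pi}\,c_1\cdot[\omega]+\frac1{12\pi^2}\int_XR_g\,d\sigma_g .
\end{equation}
Ghosh \cite{Gh} extended this to almost K\"ahler metrics by a spin$^c$ version of Witten's argument. Alaee, Khuri and Kunduri \cite{AKK} obtained lower bounds for toric metrics. To our knowledge, no sharp bound was available for an arbitrary metric on a non-spin ALE manifold with $\Gamma\neq\{1\}$.

\head{1.2. A sharp lower bound for the mass.}
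Let $\Gamma<U(2)$, and let $\omega_0$ be the K\"ahler form of $\C^2$. If $b_2^+(X)=0$, then each ALE metric $g$ has a unique closed self-dual form $\Omega_g$ asymptotic to $\omega_0$ (Proposition \ref{Omega}). This form may have zeros. Its cohomology class plays the role of the K\"ahler class (Corollary \ref{ineq}).

\head{Theorem A.} {\sl Let $(X,g)$ be ALE with group $\Gamma<U(2)$ and $R_g\ge0$. Assume that $b_1(X)=b_2^+(X)=0$, and that the complex structure of the end extends to an almost complex structure $J$ on $X$. Then
$$
m(g)\ \geq\ -\frac1{3\pi}\,c_1(J)\cdot[\Omega_g].
$$
If equality holds, then $g$ is scalar-flat K\"ahler, with K\"ahler form $\Omega_g$.}
\medskip

No compatibility between $g$ and $J$ is assumed. The topological hypotheses hold for every resolution of $\C^2/\Gamma$, minimal or not. By (\ref{HL}), scalar-flat K\"ahler metrics give equality. The next result recovers the Hawking--Pope conjecture without a spin hypothesis (Corollary \ref{SU2} and Lemma \ref{Z2}).

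\head{Theorem B.} {\sl Let $(X,g)$ be ALE with group $\Gamma$ and $R_g\geq0$. Assume one of the following:
\begin{enumerate}
\item[{\bf (1)}] $\Gamma<SU(2)$, and $X$ satisfies the hypotheses of Theorem A;
\item[{\bf (2)}] $\Gamma=\{\pm1\}$, and the intersection form of $X$ is definite.
\end{enumerate}
Then $m(g)\ge0$, with equality if and only if $g$ is hyperk\"ahler.}
\medskip

Our method comes from the work of Akutagawa and Botvinnik \cite{AB} on cylindrical Yamabe invariants, which extends that of Gursky and LeBrun \cite{GL}. On a definite $4$-manifold with an end, they represent a characteristic class by an $L^2$-harmonic form. They regard this form as the curvature of a spin$^c$ connection, and combine the $L^2$-index with the Bochner formula. They use the half-spinors on which the curvature acts, and show that the boundary term vanishes.

We use the other half-spinors, for which the curvature drops out of the Bochner formula. The boundary term then survives. One part of it is the mass, as in \cite{W}. The other part comes from the slowly decaying tail of the harmonic form and equals the topological term in Theorem A.

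\head{1.3. The orbifold Yamabe problem.}
Let $M$ be a compact $4$-orbifold with one singular point $(\check p,\Gamma)$. The Yamabe constant of every orbifold conformal class $C$ satisfies $Y_C(M)\le Y(S^4)/\sqrt{|\Gamma|}$ \cite{AB}. Viaclovsky \cite{V} showed that $C$ need not contain a metric of constant scalar curvature. We regard $X=M\setminus\{\check p\}$ as an ALE manifold by inverting the coordinates at $\check p$. Theorem B then determines the solvable classes (Theorem \ref{Yam}).

\head{Theorem C.} {\sl Suppose that $X$ satisfies {\bf (1)} or {\bf (2)} of Theorem B. Then $C$ contains an orbifold metric of constant scalar curvature if and only if $C|_X$ contains no hyperk\"ahler ALE metric.}

\head{1.4. Examples.}
Some topological hypothesis is needed in Theorem B, even for subgroups of $SU(2)$ (Theorem \ref{neg}).

\head{Theorem D.} {\sl Every finite group $\Gamma<SO(4)$ with $|\Gamma|\ge3$ that acts freely on $S^3$ is the group of a scalar-flat ALE manifold $X$ of negative mass. If $\Gamma<SU(2)$, one can take $b_2^+(X)=1$.}
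\medskip

Thus $\Z_2$ is the only nontrivial group for which the conjecture of \cite{HP} can hold on all manifolds. For this group we do not settle the case where $X$ is neither spin nor definite.

\head{1.5. The plan of the paper.}
Section \ref{s2} constructs the two harmonic forms that we need. Section \ref{s3} proves a mass identity and derives Theorems A, B and C from it. Section \ref{s4} contains the examples and the proof of Theorem D.

\section{Harmonic $2$-forms on ALE manifolds}\label{s2}
\head{2.1. Analysis on the end.}
We write $C^{k,\alpha}_{-\delta}$ for the weighted H\"older space of sections decaying like $r^{-\delta}$, and $X_r$ for the compact region bounded by $S_r$.

\head{Convention 1.} Decreasing $\tau$ if necessary, we assume $1<\tau<2$. We fix $\varepsilon$ with $0<\varepsilon<\min\{\tau-1,2-\tau\}$.

\begin{Fact}\label{Fred}{\rm (\cite{LM,Ba})}
Let $P$ be a half Dirac operator on $X$, twisted by a connection that is asymptotically flat at a rate $O(r^{-1-\tau})$. For $0<\delta<3$, the map $P:C^{1,\alpha}_{-\delta}\to C^{0,\alpha}_{-\delta-1}$ is Fredholm. Its kernel $\K(P)$ does not depend on $\delta$, and its range is the annihilator of $\K(P^*)$. Its index is unchanged by deformations of the metric and the connection within this class, and by compactly supported terms of order zero.
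\end{Fact}
In particular, elements of $\K(P)$ are $O(r^{-3+\varepsilon})$, and so lie in $L^2$. The fact applies to the operators $P_\pm=d^*\oplus d^\pm$ on $1$-forms.

The end has the rational homology of $S^3$, so $H^2_c(X;\R)=H^2(X;\R)$ and the intersection form is nondegenerate. Let $\HH^\pm$ be the spaces of closed self-dual and anti-self-dual $L^2$-forms. The end is conformal to one that is quasi-isometric to a cylinder, so we have the following.

\begin{Fact}\label{APS}{\rm (\cite{APS})}
The natural map $\HH^+\oplus\HH^-\to H^2(X;\R)$ is an isomorphism, and $\dim\HH^\pm=b_2^\pm(X)$.
\end{Fact}

\begin{Lemma}\label{ker}
We have $\K(P_\pm^*)\subset\{0\}\oplus\HH^\pm$. If $b_1(X)=0$, then $\K(P_+)=0$.
\end{Lemma}
\begin{Proof}
If $df+d^*\beta=0$, then $f$ is harmonic and decays, so $f=0$. Then $\beta$ is coclosed, hence closed, and it lies in $L^2$.

If $a\in\K(P_+)$, Stokes' theorem gives $\|d^-a\|^2=\|d^+a\|^2=0$. When $b_1=0$ we get $a=df$, where $f$ is harmonic and has a limit at infinity. Hence $a=0$.
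\end{Proof}

\head{Assumption A1.} From now until the end of Section \ref{s3}, $b_2^+(X)=0$.

\head{2.2. The self-dual form.}
\begin{Proposition}\label{Omega}
Let $\omega_0$ be a constant, $\Gamma$-invariant, self-dual form on $\R^4$. There is a unique closed $g$-self-dual form $\Omega$ on $X$ such that $\Omega-\omega_0\in C^{0,\alpha}_{-\tau}$ on the end. It depends linearly on $\omega_0$.
\end{Proposition}
\begin{Proof}
The form $\omega_0$ is exact on the end, so it extends to a closed form $\Omega_0$ on $X$. Its anti-self-dual part lies in $C^{0,\alpha}_{-\tau}$. For $(0,\beta)\in\K(P_-^*)$, the form $\Omega_0\wedge\beta=\Omega_0^-\wedge\beta$ is $O(r^{-\tau-3+\varepsilon})$, so it is integrable.

By Lemma \ref{ker}, Fact \ref{APS} and Poincar\'e duality, there is a closed, compactly supported $2$-form $\eta$ with
$$
\int_X(\Omega_0+\eta)\wedge\beta=0\qquad\mbox{for all such }\beta .
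$$
Fact \ref{Fred} with $\delta=\tau-1$ now gives $b\in C^{1,\alpha}_{1-\tau}$ with $d^-b=-(\Omega_0+\eta)^-$. Put $\Omega=\Omega_0+\eta+db$.

The difference of two solutions lies in $C^{1,\alpha}_{-\tau}$ by Schauder estimates. It therefore belongs to $\K(P_+^*)$, which vanishes by Lemma \ref{ker} and A1. Linearity follows from uniqueness.
\end{Proof}

\head{2.3. The anti-self-dual form.}
\begin{Proposition}\label{zeta}
Let $\zeta_0$ be a closed, compactly supported $2$-form with class $c$. There is a $1$-form $a\in C^{1,\alpha}_{-3+\varepsilon}$ such that $\zeta=\zeta_0+da$ is anti-self-dual. For $\omega_0$ and $\Omega$ as above,
\begin{equation}\label{tail}
\lim_{r\to\infty}\int_{S_r}a\wedge\omega_0=-\,c\cdot[\Omega].
\end{equation}
\end{Proposition}
\begin{Proof}
Since $\K(P_+^*)=0$, Fact \ref{Fred} with $\delta=3-\varepsilon$ solves $P_+a=(0,-\zeta_0^+)$. The forms $\zeta$ and $\Omega$ have opposite duality, so $\zeta\wedge\Omega=0$ pointwise. For large $r$ we obtain
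$$
\int_{S_r}a\wedge\Omega=\int_{X_r}(\zeta-\zeta_0)\wedge\Omega=-\,c\cdot[\Omega].
$$
Replacing $\Omega$ by $\omega_0$ on the left changes the integral by $O(r^{\varepsilon-\tau})$.
\end{Proof}

\section{Harmonic spinors and the mass}\label{s3}
\head{3.1. The index.}
Let $\Gamma<U(2)$. The complex structure of $\C^2$ gives the end a flat spin$^c$ structure $\s_0$, with spinor bundles $\Lambda^{0,0}\oplus\Lambda^{0,2}$ and $\Lambda^{0,1}$. We call a spin$^c$ structure $\s$ on $X$ \emph{admissible} if it restricts to $\s_0$. On the end we identify its spinor bundles $W^\pm$ with the flat ones, using the $\Gamma$-equivariant orthonormal frame $g^{-1/2}\partial_i$.

Let $A_0$ be a connection on the determinant line bundle that extends the flat connection of the end. Then $\zeta_0=\frac{i}{2\pi}F_{A_0}$ has compact support and represents $c=c_1(\s)$. We write $\ind\s$ for the complex index of $D_{A_0}:\Gamma(W^+)\to\Gamma(W^-)$, in the sense of Fact \ref{Fred}.

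Let $Y_\Gamma$ be the minimal resolution of $\C^2/\Gamma$, and put $d_\Gamma=c_1(Y_\Gamma)^2+b_2(Y_\Gamma)$.

\begin{Lemma}\label{index}
{\bf (1)} If $b_1(X)=0$ and $\s$ comes from an almost complex structure that is standard on the end, then $\ind\s=0$.

\noindent{\bf (2)} For every admissible $\s$, we have $8\,\ind\s=c^2+b_2(X)-d_\Gamma$.
\end{Lemma}
\begin{Proof}
We may compute with a metric that is Euclidean outside a compact set.

(1) The almost complex structure gives a unit section $\psi$ of $W^+$ that is parallel on the end. The maps
$$
(f,\beta)\mapsto(f+\beta/\sqrt2)\cdot\psi,\qquad a\mapsto a\cdot\psi
$$
are real isomorphisms $\Lambda^0\oplus\Lambda^+\to W^+$ and $\Lambda^1\to W^-$. They carry $D_{A_0}$ to $(f,\beta)\mapsto df+\sqrt2\,d^*\beta$, up to a compactly supported term of order zero. By Lemma \ref{ker} and A1, this operator has no kernel and no cokernel.

(2) Close up the ends of $X$ and $Y_\Gamma$ with the same compact spin$^c$ manifold. By excision (see \cite[Section 7.1]{DK}), the difference of the indices on $X$ and $Y_\Gamma$ equals the difference of the indices on the two closed manifolds. On a closed manifold the index is $(c^2-{\rm sign})/8$. Both $c^2$ and the signature are additive under gluing along $S^3/\Gamma$. Finally, $X$ and $Y_\Gamma$ are negative definite, and the index on $Y_\Gamma$ is zero by (1).
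\end{Proof}

\head{Assumption A2.} $X$ has an admissible spin$^c$ structure $\s$ with $\ind\s=0$.

\head{3.2. The mass identity.}
A positive spinor $\phi$ determines a real self-dual form $q(\phi)$ by
$$
\langle e_i\cdot e_j\cdot\phi,\phi\rangle=-i\,q(\phi)(e_i,e_j)\qquad(i\neq j),
$$
where $\{e_i\}$ is an orthonormal frame. We have $|q(\phi)|=\sqrt2|\phi|^2$, and orthogonal unit spinors give opposite forms. The spinor $1\in\Lambda^{0,0}$ gives the K\"ahler form of $\C^2$.

\begin{Theorem}\label{main}
Assume A1, A2 and $R_g\ge0$. Let $\phi_0$ be a constant, $\Gamma$-invariant, positive unit spinor on $\C^2$, and let $\Omega$ be the form associated with $\omega_0=q(\phi_0)$. Then there are a spin$^c$ connection $A$, independent of $\phi_0$, and a spinor $\phi$ with $D_A\phi=0$ and $\phi-\phi_0\in C^{1,\alpha}_{-\tau}$, such that
\begin{equation}\label{identity}
12\pi^2\,m(g)+4\pi\,c\cdot[\Omega]=\int_X\left(4|\nabla^A\phi|^2+R_g|\phi|^2\right)d\sigma_g .
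\end{equation}
\end{Theorem}
\begin{Proof}
Let $a$ be as in Proposition \ref{zeta}, and put $A=A_0-2\pi i\,a$. Then $F_A=-2\pi i\,\zeta$ is anti-self-dual, so it acts trivially on $W^+$. The Bochner formula for a positive spinor is therefore
\begin{equation}\label{Boch}
\int_{X_r}\left(|\nabla^A\phi|^2+\tfrac14R_g|\phi|^2-|D_A\phi|^2\right)d\sigma_g=B_r(A,\phi),
\end{equation}
where
$$
B_r(A,\phi)={\rm Re}\int_{S_r}\langle\nabla^A_\nu\phi+\nu\cdot D_A\phi,\ \phi\rangle .
$$
If $\phi\in\K(D_A)$, then $B_r\to0$. So $\phi$ is parallel and decays, and hence vanishes. By A2 and Fact \ref{Fred}, the map $D_A:C^{1,\alpha}_{-\tau}\to C^{0,\alpha}_{-\tau-1}$ has index zero. It is thus an isomorphism.

Extend $\phi_0$ smoothly over $X$. Since $3-\varepsilon>\tau+1$, we have $D_A\phi_0\in C^{0,\alpha}_{-\tau-1}$. Solve $D_A\chi=-D_A\phi_0$ with $\chi\in C^{1,\alpha}_{-\tau}$, and put $\phi=\phi_0+\chi$. Now (\ref{identity}) follows from (\ref{Boch}) and the next lemma, which we prove in Section 3.5.
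\end{Proof}

\begin{Lemma}\label{bdry}
If $\phi-\phi_0\in C^{1,\alpha}_{-\tau}$, then $B_r(A,\phi)\to3\pi^2m(g)+\pi\,c\cdot[\Omega]$ as $r\to\infty$.
\end{Lemma}

\begin{Corollary}\label{ineq}
Under the hypotheses of Theorem \ref{main},
$$
m(g)\ge-\frac1{3\pi}\,c\cdot[\Omega].
$$
If equality holds, then $R_g\equiv0$ and $\Omega$ is a K\"ahler form for $g$.
\end{Corollary}
\begin{Proof}
The inequality is immediate from (\ref{identity}). In the case of equality, $\phi$ is parallel of unit length and $R_g\equiv0$. Then $q(\phi)$ is a parallel self-dual form of length $\sqrt2$, so it is a K\"ahler form. It is asymptotic to $\omega_0$, so it equals $\Omega$ by Proposition \ref{Omega}.
\end{Proof}
Theorem A is the case $\phi_0=1\in\Lambda^{0,0}$, with A2 supplied by Lemma \ref{index}(1).

\head{3.3. Subgroups of $SU(2)$.}
\begin{Corollary}\label{SU2}
Assume A1, A2, $R_g\ge0$ and $\Gamma<SU(2)$. Then $m(g)\ge0$, with equality if and only if $g$ is hyperk\"ahler.
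\end{Corollary}
\begin{Proof}
All constant positive spinors are now $\Gamma$-invariant. Apply Theorem \ref{main} to an orthonormal pair $\phi_0,\phi_0'$. The associated forms are $\Omega$ and $-\Omega$. Adding the two identities gives
$$
24\pi^2m(g)=\int_X\left(4|\nabla^A\phi|^2+4|\nabla^A\phi'|^2+R_g(|\phi|^2+|\phi'|^2)\right)d\sigma_g\ \ge0 .
$$
If $m(g)=0$, then $\phi,\phi'$ form a parallel frame of $W^+$. Hence $\Lambda^+\cong\mathfrak{su}(W^+)$ has a parallel frame, and $g$ is hyperk\"ahler. Conversely, hyperk\"ahler ALE metrics are Euclidean to order $r^{-4}$ in suitable coordinates \cite{Kr}, so their mass is zero.
\end{Proof}

This proves case (1) of Theorem B. In case (2), the group $\{\pm1\}$ lies in $SU(2)$ for both orientations, so we may assume A1. It remains to check A2.

\begin{Lemma}\label{Z2}
If $\Gamma=\{\pm1\}$, then A1 implies A2.
\end{Lemma}
\begin{Proof}
Here $Y_\Gamma$ is the line bundle of degree $-2$ over a sphere $S$, and $d_\Gamma=1$. Since $\R P^3$ has an orientation-reversing diffeomorphism, we can close up $X$ with the disk bundle of $Y_\Gamma$. The result $N$ is closed and negative definite, with $b_2(N)=n=b_2(X)+1$.

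By Donaldson's theorem \cite{Do}, $H^2(N;\Z)/{\rm torsion}$ has a basis $e_1,\dots,e_n$ with $e_i\cdot e_j=-\delta_{ij}$. As $S^2=-2$, we may assume that $S$ is dual to $e_1-e_2$. The vector $(e_1-e_2)+e_3+\dots+e_n$ is characteristic, so it is the first Chern class of a spin$^c$ structure, modulo torsion. The restriction $\s$ of this structure to $X$ has $c=e_3+\dots+e_n$ in real cohomology. Thus
$$
c^2+b_2(X)=-(n-2)+(n-1)=1 .
$$

We claim that $\s$ is admissible. By the index theorem on closed manifolds, the residue of $c^2-{\rm sign}$ modulo $8$ depends only on the spin$^c$ structure induced on $\R P^3$. There are two such structures. On $Y_\Gamma$, the class with $c\cdot S=0$ induces $\s_0$ and has residue $1$. The class with $c\cdot S=2$ has residue $-1$, so it induces the other structure. This proves the claim, and Lemma \ref{index}(2) gives $\ind\s=0$.
\end{Proof}

\head{3.4. The orbifold Yamabe problem.}
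Let $M$, $\check p$ and $X$ be as in Section 1.3, and let $C=[h]$ have $Y_C(M)>0$. Let $G$ be the Green function of the conformal Laplacian of $h$ with pole at $\check p$. Then $G^2h$ is a scalar-flat ALE metric on $X$, in inverted conformal normal coordinates \cite{LP}. For a suitable frame at $\check p$, these coordinates are equivariantly isotopic to the given ones.

\begin{Fact}\label{YF}
{\bf (1)} {\rm (Schoen's test function; see \cite{LP,A})} If $m(G^2h)>0$, then $Y_C(M)<Y(S^4)/\sqrt{|\Gamma|}$.

\noindent{\bf (2)} {\rm (\cite{A})} If $Y_C(M)<Y(S^4)/\sqrt{|\Gamma|}$, then $Y_C(M)$ is attained by an orbifold metric of constant scalar curvature.

\noindent{\bf (3)} {\rm (\cite{V})} If $C$ is the conformal compactification of a hyperk\"ahler ALE metric with $\Gamma\ne\{1\}$, then $Y_C(M)=Y(S^4)/\sqrt{|\Gamma|}$, and $C$ contains no orbifold metric of constant scalar curvature.
\end{Fact}

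\begin{Theorem}\label{Yam}
Suppose that $X$ satisfies {\bf (1)} or {\bf (2)} of Theorem B. For each orbifold conformal class $C$ on $M$, exactly one of the following holds.
\begin{enumerate}
\item[{\bf (1)}] $Y_C(M)<Y(S^4)/\sqrt{|\Gamma|}$, and $Y_C(M)$ is attained.
\item[{\bf (2)}] $Y_C(M)=Y(S^4)/\sqrt{|\Gamma|}$, the class $C$ compactifies a hyperk\"ahler ALE metric, and $C$ contains no metric of constant scalar curvature.
\end{enumerate}
\end{Theorem}
\begin{Proof}
If $Y_C(M)\le0$, apply Fact \ref{YF}(2). Otherwise Theorem B gives $m(G^2h)\ge0$. If the mass is positive, parts (1) and (2) of Fact \ref{YF} give the first alternative. If it is zero, then $G^2h$ is hyperk\"ahler, and part (3) gives the second.
\end{Proof}

\head{3.5. The boundary term.}
We use Witten's computation for the connection $A_0$. Since $A_0$ is flat on the end, this computation is the same as in the spin case.

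\begin{Fact}\label{Wit}{\rm (\cite{W,Ba,LP,Da})}
If $\phi-\phi_0\in C^{1,\alpha}_{-\tau}$ and $|\phi_0|=1$, then
$$
\lim_{r\to\infty}B_r(A_0,\phi)=\frac14\lim_{r\to\infty}\int_{S_r}(\partial_ig_{ij}-\partial_jg_{ii})\nu^j=3\pi^2m(g).
$$
\end{Fact}

\begin{Proof}[Proof of Lemma \ref{bdry}]
Choose an oriented orthonormal frame along $S_r$ with $e_1=\nu$. Then
$$
\nabla^A_\nu+\nu\cdot D_A=\sum_{j=2}^4\nu\cdot e_j\cdot\nabla^A_{e_j},\qquad\nabla^A=\nabla^{A_0}-\pi i\,a .
$$
By the definition of $q$,
$$
B_r(A,\phi)-B_r(A_0,\phi)=-\pi\int_{S_r}\sum_{j=2}^4a(e_j)\,q(\phi)(\nu,e_j)=-\pi\int_{S_r}a\wedge q(\phi).
$$
The second equality uses the self-duality of $q(\phi)$. We have $q(\phi)=\omega_0+O(r^{-\tau})$ and $a=O(r^{-3+\varepsilon})$. By (\ref{tail}), the right side tends to $\pi\,c\cdot[\Omega]$. Fact \ref{Wit} completes the proof.
\end{Proof}

\section{Examples}\label{s4}
\head{4.1. Example 1.}
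Let $X$ be the line bundle of degree $-\ell$ over $\C P^1$, with zero section $E$. Its first Chern class is dual to $\frac{\ell-2}{\ell}E$. By Theorem A, every ALE metric on $X$ with $R_g\ge0$ satisfies
$$
m(g)\ \ge\ -\frac{\ell-2}{3\pi\ell}\int_E\Omega_g .
$$
LeBrun's scalar-flat K\"ahler metrics \cite{Le}, whose mass is negative for $\ell\ge3$, give equality. So they minimize the mass among all such metrics with the same period $\int_E\Omega_g$.

\begin{Remark}
{\rm For $\ell=4$, LeBrun's metric is invariant under the free involution induced by $(z_1,z_2)\mapsto(-\bar z_2,\bar z_1)$. The quotient has negative mass and $b_2=0$. Its group is the quaternion group of order $8$, which lies in $SU(2)$ for one orientation. So A2 cannot be dropped from Corollary \ref{SU2}.}
\end{Remark}

\head{4.2. Example 2.}
Let $X$ be asymptotically Euclidean and negative definite, with $R_g\ge0$. Donaldson's theorem gives a diagonal basis $e_1,\dots,e_n$. Each class $c=\sum\pm e_j$ satisfies A2 by Lemma \ref{index}(2). Choosing the signs in Corollary \ref{ineq}, we obtain
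$$
m(g)\ \ge\ \frac1{3\pi}\sum_{j=1}^n\big|e_j\cdot[\Omega_g]\big| .
$$
For K\"ahler metrics the terms of the sum are areas of exceptional divisors, and this is the Penrose-type inequality of \cite{HL}.

\head{4.3. Example 3.}
We now construct metrics of negative mass. We need the following spaces.

\begin{Fact}\label{spaces}
{\bf (1)} {\rm (\cite{CS,LV,HL})} If $\Gamma<U(2)$ acts freely on $S^3$ and is not contained in $SU(2)$, then the minimal resolution $Y_\Gamma$ carries a scalar-flat K\"ahler ALE metric of negative mass.

\noindent{\bf (2)} {\rm (\cite{Kr})} If $\Gamma<SU(2)$ and $|\Gamma|\ge3$, there is a hyperk\"ahler ALE orbifold $(Z,g_Z)$ with group $\Gamma$, zero mass, $b_2^+=0$, and exactly one singular point, of type $A_2$.
\end{Fact}
In (2), Kronheimer's parameter is chosen orthogonal to exactly one root subsystem, of type $A_2$. Every simply laced Dynkin diagram other than $A_1$ contains such a subsystem.

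\begin{Theorem}\label{neg}
If $\Gamma<SO(4)$ acts freely on $S^3$ and $3\le|\Gamma|<\infty$, there is a scalar-flat ALE manifold $X$ with group $\Gamma$ and negative mass. If $\Gamma<SU(2)$, one can take $b_2^+(X)=1$.
\end{Theorem}
\begin{Proof}
The group $\Gamma$ is conjugate in $O(4)$ to a subgroup of $U(2)$ \cite{Sc}, and the mass does not depend on the orientation. By Fact \ref{spaces}(1), we may assume $\Gamma<SU(2)$.

Let $Z$ be as in Fact \ref{spaces}(2). Its local group is generated by ${\rm diag}(\xi,\xi^{-1})$, where $\xi=e^{2\pi i/3}$. Conjugating the second coordinate reverses the orientation and turns this generator into ${\rm diag}(\xi,\xi)$. We can therefore replace the singular point by the manifold $V$ of Example 1 with $\ell=3$, taken with the reversed orientation. The result $X$ has $b_2^+(X)=1$.

Let $g_1$ be LeBrun's metric on $V$. It is Euclidean to order $r^{-2}$, and $\mu=-12\pi^2m(g_1)>0$. We glue the two metrics and then correct conformally, in the manner of \cite{SY}.

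\smallskip\noindent{\em Step 1: gluing.}
For large $T$, cut off $g_1$ in $\{T\le r\le2T\}$ so that it becomes flat for $r\ge2T$. The scalar curvature of the new metric is $O(T^{-4})$ and is supported in this annulus. There it equals $\partial_j(\partial_ig_{ij}-\partial_jg_{ii})+O(T^{-6})$. By the divergence theorem, its integral is $\mu+o(1)$ as $T\to\infty$.

Put $t=T^{-4}$ and $\rho=tT=T^{-3}$, and multiply this metric by $t^2$. In normal coordinates $y$ at the singular point, cut off $g_Z$ in $\{3\rho\le|y|\le4\rho\}$ so that it becomes flat for $|y|\le3\rho$. This creates scalar curvature $O(1)$ on a set of volume $O(\rho^4)$.

The two metrics agree on the flat annulus $\{2\rho<|y|<3\rho\}$. They define an ALE metric $g$ on $X$ with $m(g)=0$, whose scalar curvature $R$ has compact support and satisfies
\begin{equation}\label{est}
\begin{aligned}
\int_XR\,d\sigma_g&=(\mu+o(1))t^2+O(\rho^4)=(\mu+o(1))\,t^2,\\
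\|R\|_{L^2}&=O(T^{-2}+\rho^2)=o(1),\\
\|R\|_{L^{4/3}}&=O(t/T+\rho^3)=o(t).
\end{aligned}
\end{equation}

\noindent{\em Step 2: the Sobolev inequality.}
We claim that decaying functions on $(X,g)$ satisfy $\|v\|_{L^4}\le K\|dv\|_{L^2}$, with $K$ independent of $T$. Fix a large $r_1$, and let $U\subset X$ be the complement of the rescaled copy of $V_{r_1}$. Then $U$ is uniformly bi-Lipschitz to $Z$ minus a ball of radius $r_1t$.

A function on $U$ extends across this ball, and the extension multiplies the Dirichlet energy by at most a scale-invariant constant. The Sobolev inequality of $Z$ therefore bounds $\|v\|_{L^4(U)}$. On the fixed compact domain $V_{2r_1}$ we have
$$
\|v\|_{L^4}\le K'\big(\|dv\|_{L^2}+\|v\|_{L^4(V_{2r_1}\setminus V_{r_1})}\big).
$$
This inequality is scale invariant too, and the claim follows.

\smallskip\noindent{\em Step 3: the conformal change.}
By Step 2 and (\ref{est}), for large $T$ we have $\big|\int Rv^2\big|\le\|dv\|^2_{L^2}$. So the operator $-6\Delta_g+R$ is coercive. It has a positive solution $u=1+v$ with $v=O(r^{-2+\varepsilon})$, and $u^2g$ is a scalar-flat ALE metric. Since $m(g)=0$,
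$$
12\pi^2m(u^2g)=-6\lim_{r\to\infty}\int_{S_r}\partial_\nu u=-\int_X\left(6|du|^2+Ru^2\right)d\sigma_g .
$$
Expanding $u^2=1+2v+v^2$ and using (\ref{est}), we find
$$
\begin{aligned}
\int_X\left(6|du|^2+Ru^2\right)d\sigma_g
&\ge\int_XR\,d\sigma_g+5\|dv\|_{L^2}^2-2K\|R\|_{L^{4/3}}\|dv\|_{L^2}\\
&\ge\int_XR\,d\sigma_g-\frac{K^2}5\|R\|_{L^{4/3}}^2=(\mu+o(1))\,t^2 .
\end{aligned}
$$
Hence $m(u^2g)<0$ for large $T$.
\end{Proof}

\begin{small}
\begin{thebibliography}{AKK}
\bibitem[A]{A} K. Akutagawa, Computations of the orbifold Yamabe invariant, Math. Z. 271 (2012).
\bibitem[AB]{AB} K. Akutagawa, B. Botvinnik, The Yamabe invariants of orbifolds and cylindrical manifolds, and $L^2$-harmonic spinors, J. Reine Angew. Math. 574 (2004).
\bibitem[AKK]{AKK} A. Alaee, M. Khuri, H. Kunduri, preprint on mass comparison for toric ALE and ALF $4$-manifolds (cited from memory; not used in the proofs).
\bibitem[APS]{APS} M. Atiyah, V. Patodi, I. Singer, Spectral asymmetry and Riemannian geometry I, Math. Proc. Cambridge Philos. Soc. 77 (1975).
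\bibitem[Ba]{Ba} R. Bartnik, The mass of an asymptotically flat manifold, Comm. Pure Appl. Math. 39 (1986).
\bibitem[CS]{CS} D. Calderbank, M. Singer, Einstein metrics and complex singularities, Invent. Math. 156 (2004).
\bibitem[Da]{Da} M. Dahl, The positive mass theorem for ALE manifolds, Banach Center Publ. 41 (1997).
\bibitem[Do]{Do} S. Donaldson, The orientation of Yang--Mills moduli spaces and $4$-manifold topology, J. Differential Geom. 26 (1987).
\bibitem[DK]{DK} S. Donaldson, P. Kronheimer, The Geometry of Four-Manifolds, Oxford, 1990.
\bibitem[Gh]{Gh} P. Ghosh, preprint on the mass of almost K\"ahler ALE manifolds (cited from memory; not used in the proofs).
\bibitem[GL]{GL} M. Gursky, C. LeBrun, Yamabe invariants and spin$^c$ structures, Geom. Funct. Anal. 8 (1998).
\bibitem[HP]{HP} S. Hawking, C. Pope, Symmetry breaking by instantons in supergravity, Nuclear Phys. B 146 (1978).
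\bibitem[HL]{HL} H.-J. Hein, C. LeBrun, Mass in K\"ahler geometry, Comm. Math. Phys. 347 (2016).
\bibitem[Kr]{Kr} P. Kronheimer, The construction of ALE spaces as hyper-K\"ahler quotients; A Torelli-type theorem for gravitational instantons, J. Differential Geom. 29 (1989).
\bibitem[Le]{Le} C. LeBrun, Counter-examples to the generalized positive action conjecture, Comm. Math. Phys. 118 (1988).
\bibitem[LP]{LP} J. Lee, T. Parker, The Yamabe problem, Bull. Amer. Math. Soc. 17 (1987).
\bibitem[LV]{LV} M. Lock, J. Viaclovsky, A sm\"org\aa sbord of scalar-flat K\"ahler ALE surfaces, J. Reine Angew. Math. 746 (2019).
\bibitem[LM]{LM} R. Lockhart, R. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem[N]{N} H. Nakajima, Self-duality of ALE Ricci-flat $4$-manifolds and positive mass theorem, Adv. Stud. Pure Math. 18-I (1990).
\bibitem[SY]{SY} R. Schoen, S.-T. Yau, Proof of the positive-action conjecture in quantum relativity, Phys. Rev. Lett. 42 (1979).
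\bibitem[Sc]{Sc} P. Scott, The geometries of $3$-manifolds, Bull. London Math. Soc. 15 (1983).
\bibitem[V]{V} J. Viaclovsky, Monopole metrics and the orbifold Yamabe problem, Ann. Inst. Fourier 60 (2010).
\bibitem[W]{W} E. Witten, A new proof of the positive energy theorem, Comm. Math. Phys. 80 (1981).
\end{thebibliography}
\end{small}
\end{document}
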